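# Smoluchowski's law for random walks that react at a distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Particles perform independent random walks on $\mathbb Z^d$, and a particle that lands near others sets off a reaction in which some particles are removed. Such systems are in general not monotone, and no duality is available for them. For reactions between neighbouring sites, Kesten proved that the density is asymptotic to $C/t$ when $d\ge 9$. We prove this law for all $d\ge3$ and all finite-range removal rules that leave at most one particle per site. The constant is determined by the two-particle system. The initial law may be any ergodic law from which isolated particles can arise. We also obtain a Poisson scaling limit and, for bounded jumps and product initial laws, a polynomial rate of convergence.

## 1. Introduction

### 1.1 Model and results

Fix integers $d\ge3$ and $R\ge1$. Let $q$ be the jump distribution of an irreducible random walk on $\mathbb Z^d$ with mean zero and finite variance; we allow $q(0)>0$. We study a Markov process $(\eta_t)_{t\ge0}$ on $\{0,1\}^{\mathbb Z^d}$ in which a particle at $x$ jumps to $y$ at rate $q(y-x)$.

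Immediately after the jump, a random subset of the particles in the $\ell^\infty$-ball $B(y,R)$ is removed. This subset may include the jumping particle. Its law depends only on $y-x$ and on the positions, relative to $y$, of the other particles in $B(y,R)$. We call this law the *removal rule*, and we impose two conditions on it.

* **(R1)** If $B(y,R)$ contains no other particle, nothing is removed.
* **(R2)** If $y$ holds another particle, at least one of the two particles at $y$ is removed.

Ordinary coalescing and annihilating random walks are special cases. So are the models with "action at a distance" of Kesten [7]. There, a jumping particle reacts whenever it finds other particles at $y$ or at a nearest neighbour of $y$, in one of three ways:

(a) the jumping particle is removed;

(b) all the particles it finds are removed;

(c) it is removed together with one of the particles it finds.

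The law of $\eta_0$ is assumed invariant and ergodic under translations, and we write $\rho(t)=\mathbb P[\eta_t(0)=1]$. Define

$$\kappa=\lim_{r\to\infty}\frac1{2r}\sum_{y\ne0}\mathbb E^{\{0,y\}}\big[\,2-|\eta_r|\,\big],\tag{1.1}$$

where $\mathbb E^{\{0,y\}}$ refers to the system started with two particles, at $0$ and $y$. Lemma 3.1 shows that the limit exists in $(0,\infty)$.

Our only further assumption is that a particle can become isolated.

* **(H)** For every $D$ there is $s\ge0$ such that $\mathbb P[\eta_s\cap B(0,D)=\{0\}]>0$.

Bernoulli product measures with density in $(0,1)$ satisfy (H), whatever the rule. The condition is also necessary for the first theorem below (Remark 7.2).

**Theorem 1.1.** *If $d\ge3$ and (H) holds, then $\lim_{t\to\infty}t\rho(t)=1/\kappa$.*

**Theorem 1.2.** *Under the same assumptions, the point process $t^{-1/d}\eta_t$ converges in law to the Poisson process on $\mathbb R^d$ with intensity $1/\kappa$.*

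**Theorem 1.3.** *Suppose in addition that $q$ has finite support and that $\eta_0$ has a product law. Then $\rho(t)=(\kappa t)^{-1}+O(t^{-1-1/1000})$.*

For simple random walk with rule (a), (b) or (c), condition (H) holds as soon as $\rho(0)>0$. If $\gamma$ denotes the escape probability of simple random walk, then $\kappa=\gamma/(1-\gamma)$ under (a) and (b), and $\kappa=2\gamma/(1-\gamma)$ under (c). See Remark 7.1.

### 1.2 Context

Smoluchowski's theory [10] treats the particles as independent at large distances and computes the reaction rate from a two-body problem. It predicts $\rho'\approx-\kappa\rho^2$, and hence $\rho(t)\sim1/(\kappa t)$, in all transient dimensions.

For ordinary coalescing walks this prediction was proved by Bramson and Griffeath [4], using duality with the voter model. Arratia [1] deduced the law for annihilating walks by a thinning argument and found the Poisson limits. Hermon, Li, Yao and Zhang [6] treated coalescing walks on more general graphs. All these proofs use exact identities that are lost when the rule is changed.

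Van den Berg and Kesten [2, 3] developed a method that does not need the voter model. They applied it to monotone systems in which particles at a common site coalesce with some probability, first for $d\ge6$ and then for $d\ge3$. The method rests on a variance estimate, for which one follows the effect of a local change through the history of the process.

When particles react at a distance, an additional particle can remove a second one and thereby spare a third, so discrepancies multiply. Kesten [7] proved that the density is asymptotic to $C/t$ for these models when $d\ge9$. This is the work closest to ours. It leaves open the dimensions $3\le d\le8$, and we know of no later work that covers them. Theorem 1.1 settles these dimensions.

For Brownian particles, Smoluchowski's equation has been derived in the Boltzmann–Grad limit; see [5, 8, 12]. There the interaction range tends to zero and the time horizon is fixed. Here the system is fixed and time tends to infinity.

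### 1.3 Ideas and structure of proof

We never compare two copies of the process over a long time. The main tool is that the system is a thinning of independent random walks. Section 2 collects random walk estimates. Section 3 constructs these walks and treats the two-particle system.

Section 4 states three estimates and deduces the theorems from them:

* from any initial configuration, local densities at time $t$ are $O(1/t)$ with very high probability;
* under (H), the density decays at most polynomially;
* a smoothed density field $u$ approximately solves a discretized form of $\partial_tu=\Delta u-\kappa u^2$.

In logarithmic time, $w=\kappa tu$ obeys an equation of Fisher–KPP type. The mean of $w$ is therefore almost increasing, and ergodicity forces $w$ to converge to $0$ or to $1$. The relevant errors in the third estimate are proportional to the density itself. Because of this, convergence to $0$ would have to be faster than every power of $t$, and the second estimate excludes that.

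The first two estimates are proved in Section 5. Pairing nearby particles to bound the density goes back to [4]. We combine it with a factorization of exponential moments over disjoint pairs of independent walks. Ráth and Valesin [9, Section 5] use such a factorization to bound a number of annihilations from above, whereas we bound the number of removals from below.

The third estimate is proved in Section 6. As in [2], we look back over a short time window and reverse the paths of two colliding particles. Section 7 contains examples and comments on the assumptions.

## 2. Notation and preliminary facts

### 2.1 Summary of notation

We write $|x|$ for the $\ell^\infty$ norm and identify a configuration with its set of occupied sites. We put $\langle g,\eta\rangle=\sum_xg(x)\eta(x)$ and $a_+=\max(a,0)$. For a stationary random field we omit the site inside expectations.

Let $(X_t)$ be the rate-one walk with jump law $q$, started at $0$. Set $p_t(x)=\mathbb P[X_t=x]$ and $\check p_t(x)=p_t(-x)$, so that $(p_t*\eta)(0)=\langle\check p_t,\eta\rangle$.

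The constants $c,C\in(0,\infty)$ may change from line to line. They depend on $d$, $q$ and the rule. Where (H) is used, they may also depend on the initial law.

### 2.2 Random walk facts

We have $\mathbb E|X_t|\le C\sqrt t$.

**Lemma 2.1.** *For $t\ge1$ there is a probability measure $\nu_t$ on $\mathbb Z^d$ such that*

$$p_t(x)\le Ct^{-d/2}\sum_y\nu_t(y)e^{-|x-y|/\sqrt t}.\tag{2.1}$$

*In particular $\|p_t\|_\infty\le Ct^{-d/2}$. Moreover, for $r\ge0$,*

$$\|p_t(\cdot-x)-p_t\|_1\le C|x|t^{-1/2},\qquad\|p_{t+r}-p_t\|_1\le C(r/t)^{1/2}.\tag{2.2}$$

*Proof.* Choose $e_1,\dots,e_m$ in the support of $q$ that generate $\mathbb Z^d$, the first $d$ being linearly independent. Then $X_t$ is the sum of $\sum_iN_ie_i$ and an independent remainder, where the $N_i$ are independent Poisson variables with means $tq(e_i)$.

For every fixed $A$ we have $\mathbb P[N_i=n]\le C_At^{-1/2}e^{-A|n-\mathbb EN_i|/\sqrt t}$. Applying this to $N_1,\dots,N_d$ and conditioning on the other terms gives (2.1).

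Shifting one $N_i$ by one changes its law by at most $Ct^{-1/2}$ in total variation. This gives the first bound in (2.2). The second follows by averaging over $x=X_r$. ∎

Let $X,Y$ be independent walks with arbitrary starting points. With probability $e^{-2}$, neither jumps during a given unit of time. The strong Markov property therefore gives

$$\mathbb P\big[|X_r-Y_r|\le R\text{ for some }r\in[a,b]\big]\le e^2\int_a^{b+1}\mathbb P\big[|X_r-Y_r|\le R\big]\,dr.\tag{2.3}$$

**Lemma 2.2.** *If $L\ge1$ and $X,Y$ start at $x,y$ with $|x-y|\le L$, then*

$$\mathbb P\big[X_r=Y_r\in B(x,L)\text{ for some }r\le L^2\big]\ge cL^{2-d}.$$

*Proof.* The local central limit theorem [11] and irreducibility give $p_r(z)\ge cL^{-d}$ for $|z|\le2L$ and $L^2/2\le r\le L^2$. So the expected time that the walks spend together in $B(x,L)$ before time $L^2$ is at least $cL^{2-d}$. By (2.1), the expected time they spend together after any meeting is at most $C$. ∎

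## 3. Construction, free walks and the two-particle system

Attach to each ordered pair $(x,y)$ a Poisson clock of rate $q(y-x)$, with an independent uniform mark at each ring. When the clock rings, a particle at $x$ jumps to $y$, and the mark is used to sample the removal rule.

The clocks that can alter a given site have bounded total rate, and each ring consults a bounded number of sites. Exploring backwards in time thus determines $\eta_t(x)$ from finitely many rings and initial states. It follows that $\eta_t$ is a factor of $\eta_0$ and an independent i.i.d. field, so its law is ergodic.

Fix a time $s$. Follow each particle $x\in\eta_s$, recording the marks of its jumps. Once it is removed, let it continue according to a private family of clocks. We call the resulting path $(X^x_r)_{r\ge0}$, with time counted from $s$, its *free walk*.

Given the history up to time $s$, the free walks are independent random walks with independent uniform marks. Indeed, living particles occupy distinct sites and use distinct clocks. The marked jump processes therefore have deterministic compensators and no common jumps, and by Watanabe's characterization they are independent Poisson processes.

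The set $\eta_{s+r}$ consists of the positions $X^x_r$ of the particles still alive. In particular, $\rho$ is non-increasing.

Now consider two labelled particles.

* For $x\ne y$, let $Q_r(x,y;a,b)$ be the probability that particles started at $x,y$ are at $a,b$ at time $r$ and that no removal has occurred.
* For $a\ne b$, let $m(a,b;z)$ be the expected number of particles removed at the site $z$ per unit time in the configuration $\{a,b\}$.

Both are set to zero on the diagonal. The function $m$ is translation invariant. A removal at $0$ requires a jump into $B(0,R)$, with the other particle in $B(0,2R)$. Hence

$$\sum_{a,b}m(a,b;0)(1+|a|+|b|)<\infty.\tag{3.1}$$

**Lemma 3.1.** *There is a translation invariant function $h(a,b)\in[0,1]$ with the following properties. The limit (1.1) exists, and*

$$0<\kappa=\tfrac12\sum_{a,b}h(a,b)m(a,b;0)<\infty.\tag{3.2}$$

*For $1\le\tau\le\sigma/2$ and $\sigma\le r\le\sigma+\tau$,*

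$$\sum_{x,y}\big|Q_r(x,y;a,b)-h(a,b)\check p_\sigma(x)\check p_\sigma(y)\big|\le C\Big(\frac1{\sqrt\tau}+\frac{|a|+|b|+\sqrt\tau}{\sqrt\sigma}\Big).\tag{3.3}$$

*Proof.* Let $\hat X,\hat Y$ be independent walks with jump law $q(-\cdot)$, started at $a,b$. To each of their jumps assign the probability that the reverse jump removes nothing, with the other particle at its current position. Let $S_r$ be the product of these probabilities over $[0,r]$, and set $S_r=0$ once the walks have met. Reversing paths gives

$$Q_r(x,y;a,b)=\mathbb E\big[S_r;\ \hat X_r=x,\ \hat Y_r=y\big].$$

The process $S$ is non-increasing. It is constant after time $\tau$ unless the walks are within distance $R$ at some time $r\ge\tau$. By (2.1) and (2.3),

$$\mathbb E[S_\tau-S_\infty]\le C\tau^{-1/2}.$$

Put $h(a,b)=\mathbb ES_\infty$. To obtain (3.3), replace $S_r$ by $S_\tau$, apply the Markov property at time $\tau$, and use (2.2).

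By translation invariance, the sum in (1.1) equals

$$\int_0^r\sum_{a,b}m(a,b;0)\sum_{x,y}Q_s(x,y;a,b)\,ds.$$

The innermost sum decreases to $h(a,b)$ as $s\to\infty$. This proves that the limit exists and is given by the formula in (3.2).

Finally, by (R2), the sum in (1.1) is at least the expected number of sites other than $0$ visited up to time $r$ by the difference of two walks. This number grows linearly in $r$, by transience. Hence $\kappa>0$. ∎

## 4. From three estimates to the main results

### 4.1 The three estimates

**Proposition 4.1.** *There is $M<\infty$ such that the following holds for all large $t$, uniformly in the initial configuration. For every probability measure $\mu$ on $\mathbb Z^d$ with $\|\mu\|_\infty\le t^{-4/3}$,*

$$\mathbb P\big[\langle\mu,\eta_t\rangle>M/t\big]\le e^{-t^{1/3}}.$$

**Proposition 4.2.** *Under (H), there is $A_0<\infty$ such that $\rho(t)\ge t^{-A_0}$ for all large $t$.*

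For the rest of this section we assume (H).

**Corollary 4.3.** *For large $t$, $r\ge t^{0.9}$, $n\le3$ and distinct sites $x_1,\dots,x_n$,*

$$\rho(t)\le C/t,\qquad\mathbb E\big[(p_r*\eta_t)^n\big]\le C\rho(t)t^{1-n},\tag{4.1}$$

$$\mathbb P[x_1,\dots,x_n\in\eta_t]\le C\rho(t/2)t^{1-n}.\tag{4.2}$$

*Proof.* By (2.1), Proposition 4.1 applies to $\mu=\check p_r$. Since $0\le p_r*\eta_t\le1$, it gives $\rho(t)\le M/t+e^{-t^{1/3}}$ and

$$\mathbb E[(p_r*\eta_t)^n]\le(M/t)^{n-1}\rho(t)+e^{-t^{1/3}}.$$

Proposition 4.2 absorbs the last term, which proves (4.1).

Using free walks from time $t/2$, the probability in (4.2) is at most $\mathbb E\prod_i(p_{t/2}*\eta_{t/2})(x_i)$. Now apply Hölder's inequality and (4.1). ∎

Fix a large $t_0$ and define

$$\beta=\tfrac1{100},\qquad\tau_k=t_k^{0.9},\qquad t_{k+1}=t_k+\tau_k,\qquad\delta_k=\tau_k/t_k.$$

Then $\sum_k\delta_k=\infty$, while $\sum_{k\ge j}\delta_kt_k^{-b}\le C_bt_j^{-b}$ for every $b>0$.

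Let $P_k$ be convolution with $p_{\tau_{k+1}}$, and put

$$u_k=p_{\tau_k}*\eta_{t_k},\qquad v_k=P_ku_k,\qquad f_k(z)=\frac z{1+\kappa\tau_kz}.$$

The map $f_k$ is the flow of the equation $z'=-\kappa z^2$ over time $\tau_k$. Both $u_k$ and $v_k$ have mean $\rho(t_k)$.

**Proposition 4.4.** *The stationary field $\Delta_k=u_{k+1}-f_k(v_k)$ satisfies*

$$|\mathbb E\Delta_k|+\mathbb E\big(|\Delta_k|-\tfrac12\delta_kt_k^{-1-\beta}\big)_+\le C\delta_kt_k^{-\beta}\rho(t_k/4).\tag{4.3}$$

*In particular, $\mathbb E|\Delta_k|\le C\delta_kt_k^{-1-\beta}$.*

Propositions 4.1 and 4.2 are proved in Section 5, and Proposition 4.4 in Section 6. We first derive the theorems from them.

### 4.2 The density has order $1/t$

Let $A(s)=\sup_{t\ge s}t\rho(t)$, which is finite by (4.1).

**Lemma 4.5.** *Let $s=t_j$. For $k>j$, put $\theta_k=(\kappa(t_k-s))^{-1}+t_k^{-1-\beta}$. Then*

$$\mathbb E(u_k-\theta_k)_+\le CA(s/4)\,t_k^{-1-\beta}.$$

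*Proof.* The increasing map $f_k$ sends $(\kappa(t_k-s))^{-1}$ to $(\kappa(t_{k+1}-s))^{-1}$. Its derivative on $[(\kappa t_k)^{-1},\infty)$ is at most $(t_k/t_{k+1})^2$. So for all $z\ge0$,

$$f_k(z)\le\frac1{\kappa(t_{k+1}-s)}+\frac{t_k^2}{t_{k+1}^2}\Big(t_k^{-1-\beta}+(z-\theta_k)_+\Big).$$

This also holds for $k=j$ with $\theta_j=\infty$, because $f_j\le(\kappa\tau_j)^{-1}$. Moreover, if $t_0$ is large,

$$t_{k+1}^{-1-\beta}-\frac{t_k^2}{t_{k+1}^2}\,t_k^{-1-\beta}=\frac{t_{k+1}^{1-\beta}-t_k^{1-\beta}}{t_{k+1}^2}\ge\tfrac12\delta_kt_k^{-1-\beta}.$$

It follows that

$$(u_{k+1}-\theta_{k+1})_+\le\frac{t_k^2}{t_{k+1}^2}(v_k-\theta_k)_++\big(|\Delta_k|-\tfrac12\delta_kt_k^{-1-\beta}\big)_+.$$

Write $b_k=\mathbb E(u_k-\theta_k)_+$, with $b_j=0$. Jensen's inequality gives $\mathbb E(v_k-\theta_k)_+\le b_k$. By (4.3),

$$t_{k+1}^2b_{k+1}\le t_k^2b_k+CA(s/4)\,\tau_kt_k^{-\beta}.$$

Summing over $k$ proves the lemma. ∎

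Taking $j=0$ gives

$$\mathbb E(\kappa t_ku_k-1)_+\le Ct_k^{-\beta}.\tag{4.4}$$

**Lemma 4.6.** *The numbers $a_k=t_k\rho(t_k)$ satisfy $\liminf_ka_k>0$.*

*Proof.* Let $s=t_j$ and $t_k\ge2s$. For $z\ge0$,

$$z-f_k(z)\le\kappa\tau_kz^2\le\kappa\tau_k\Big(\theta_kz+z^{3/2}(z-\theta_k)_+^{1/2}\Big).$$

By Cauchy–Schwarz, (4.1) and Lemma 4.5,

$$\mathbb E\big[v_k^{3/2}(v_k-\theta_k)_+^{1/2}\big]\le CA(s/4)\,t_k^{-2-\beta/2}.$$

Together with the bound on $\mathbb E\Delta_k$ in (4.3), this yields

$$\rho(t_{k+1})\ge(1-\kappa\tau_k\theta_k)\rho(t_k)-CA(s/4)\,\delta_kt_k^{-1-\beta/2}.$$

We have $\kappa\tau_k\theta_k\le\delta_k(1+2s/t_k+\kappa t_k^{-\beta})$. Multiplying by $t_{k+1}=(1+\delta_k)t_k$, we get

$$a_{k+1}\ge\Big(1-C\delta_k\big(s/t_k+t_k^{-\beta}\big)\Big)a_k-CA(s/4)\,\delta_kt_k^{-\beta/2}.$$

If $t_0$ is large, the factors multiplying $a_k$ are at least $1/2$. Their product over $t_k\ge2s$ is then bounded below uniformly in $s$. Hence

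$$\liminf_ma_m\ge ca_k-CA(s/4)s^{-\beta/2}\qquad\text{whenever }t_k\ge2s.$$

Suppose that the left side is zero. Since $\rho$ is monotone, we obtain $A(4s)\le Cs^{-\beta/2}A(s/4)$ for every $s=t_j$. For large $r$, choose $t_j\in[4r,8r]$. Then

$$A(32r)\le Cr^{-\beta/2}A(r).$$

So $A$ decays faster than every power, which contradicts Proposition 4.2. ∎

### 4.3 Proofs of the theorems

*Proof of Theorem 1.1.* Define

$$w_k=\min(\kappa t_ku_k,1),\qquad\alpha_k=\mathbb Ew_k,\qquad g_k(y)=\frac{(1+\delta_k)y}{1+\delta_ky}.$$

We have $\kappa t_{k+1}f_k(z)=g_k(\kappa t_kz)$. The map $g_k$ is increasing and fixes $1$. Therefore

$$w_{k+1}\ge g_k(P_kw_k)-r_k,\qquad\text{where }r_k=\kappa t_{k+1}|\Delta_k|\text{ and }\mathbb Er_k\le C\delta_kt_k^{-\beta}.\tag{4.5}$$

For $y\in[0,1]$ we have $g_k(y)\ge y+\frac12\delta_ky(1-y)$. Take expectations in (4.5). Since $\alpha_k\in[0,1]$ and $\sum_k\mathbb Er_k<\infty$, the sequence $\alpha_k$ has a limit $\alpha$, and

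$$\sum_k\delta_k\,\mathbb E\big[P_kw_k\,(1-P_kw_k)\big]<\infty.\tag{4.6}$$

Next, iterate the weaker inequality $w_{k+1}\ge P_kw_k-r_k$. The composition $P_{k-1}\cdots P_j$ is convolution with $p_{t_{k+1}-t_{j+1}}$. So for $k>j$,

$$\mathbb E(\alpha_j-w_k)_+\le\operatorname{Var}\big(p_{t_{k+1}-t_{j+1}}*w_j\big)^{1/2}+Ct_j^{-\beta}.\tag{4.7}$$

The field $w_j$ is ergodic, so the spectral measure of its covariance has no atom at the origin. By irreducibility, the Fourier transform of $p_r$ tends to zero at every other point of the torus. Hence the variance in (4.7) tends to zero as $k\to\infty$.

Letting $j\to\infty$ afterwards gives $\mathbb E(\alpha-w_k)_+\to0$. Since $\mathbb Ew_k\to\alpha$, it follows that $w_k\to\alpha$ in $L^1$, and so does $P_kw_k$. As $\sum_k\delta_k=\infty$, (4.6) forces $\alpha\in\{0,1\}$.

By (4.4) we have $\kappa a_k\to\alpha$, so Lemma 4.6 gives $\alpha=1$. We have shown that

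$$\kappa t_ku_k\to1\quad\text{in }L^1.\tag{4.8}$$

The theorem follows because $\rho$ is monotone and $t_{k+1}/t_k\to1$. ∎

*Proof of Theorem 1.2.* Let $t\in[t_{k+1},t_{k+2})$, and run the free walks from $\eta_{t_k}$ until time $t$. The expected number of removed particles that end in $B(0,Kt^{1/d})$ is at most $CK^dt(\rho(t_k)-\rho(t))$. This tends to zero for fixed $K$, so we may replace $\eta_t$ by the free configuration.

Let $\varphi\ge0$ be continuous with compact support. Given $\eta_{t_k}$, the Laplace functional of the rescaled free configuration is

$$\prod_{x\in\eta_{t_k}}(1-\pi_x),\qquad\pi_x=\sum_yp_{t-t_k}(y-x)\big(1-e^{-\varphi(t^{-1/d}y)}\big).$$

Here $\max_x\pi_x\le Ct\tau_k^{-d/2}\to0$. Also $p_{t-t_k}*\eta_{t_k}=p_{t-t_{k+1}}*u_k$. So (4.8) gives $\sum_{x\in\eta_{t_k}}\pi_x\to\kappa^{-1}\int(1-e^{-\varphi})$ in $L^1$, as required. ∎

*Proof of Theorem 1.3.* When $q$ has finite support, the backward exploration of Section 3 has bounded speed. More precisely, counting chains of rings shows that the exploration from $(0,t)$ leaves $B(0,n)$ with probability at most $e^{-cn}$ for $n\ge Ct$.

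For $n\ge Ct_j$, the variable $w_j(0)$ is thus within $Ct_je^{-cn}$ in $L^1$ of a $[0,1]$-valued function of the clocks and initial states in $B(0,2n)$. Since $\eta_0$ has a product law,

$$\sum_x\big|\operatorname{Cov}(w_j(0),w_j(x))\big|\le Ct_j^d,\qquad\operatorname{Var}(p_r*w_j)\le Ct_j^dr^{-d/2}.$$

Given a large $m$, choose $k$ and $j$ with $t_k^{1+\beta/6}\asymp t_m$ and $t_j^3\asymp t_k$. Then $\alpha_j\ge1/2$, and (4.7) gives $\mathbb E(\frac12-w_k)_+\le Ct_k^{-\beta/3}$.

The numbers $y_i=t_i/(t_i+t_k)$ satisfy $y_k=\frac12$ and $g_i(y_i)=y_{i+1}$. The map $g_i$ is $(1+\delta_i)$-Lipschitz. By (4.5) and Jensen's inequality,

$$\mathbb E(y_{i+1}-w_{i+1})_+\le(1+\delta_i)\,\mathbb E(y_i-w_i)_++\mathbb Er_i.$$

Iterating from $i=k$, we obtain

$$1-\alpha_m\le\frac{t_k}{t_m}+C\,\frac{t_m}{t_k}\,t_k^{-\beta/3}\le Ct_m^{-1/601}.$$

Combine this with (4.4) and the monotonicity of $\rho$. ∎

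## 5. A priori bounds on the density

### 5.1 Proof of Proposition 4.1

The main step is an exponential moment bound at the diffusive scale.

**Lemma 5.1.** *There is $c_0>0$ such that, for every initial configuration, every $t\ge1$ and every $y\in\mathbb Z^d$,*

$$\mathbb E\exp\Big(c_0\sum_{x\in\eta_t}e^{-|x-y|/\sqrt t}\Big)\le\exp\big(Ct^{d/2-1}\big).$$

We explain first how the proposition follows.

*Proof of Proposition 4.1.* Put $s=t/2$ and $W_y=\sum_{x\in\eta_s}e^{-|x-y|/\sqrt s}$. We use free walks from time $s$, the inequality $e^z\le1+2z$ on $[0,1]$, and (2.1). This gives

$$\mathbb E\big[e^{t^{4/3}\langle\mu,\eta_t\rangle}\,\big|\,\eta_s\big]\le\exp\big(2t^{4/3}\langle\mu,p_s*\eta_s\rangle\big)\le\exp\Big(\lambda c_0\sum_y\nu(y)W_y\Big),$$

where $\nu$ is a deterministic probability measure and $\lambda=Ct^{4/3-d/2}$.

For large $t$ we have $\lambda\le1$. By Jensen's inequality and Lemma 5.1, the expectation of the right side is at most $\exp(C\lambda s^{d/2-1})\le\exp(C't^{1/3})$. Markov's inequality gives the result with $M=C'+1$. ∎

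*Proof of Lemma 5.1.* We may take $y=0$. Let $T$ be an independent exponential time with mean $t$, and define

$$\psi(x)=\mathbb E\,e^{-|x+X_T|/\sqrt t}.$$

Then

$$ce^{-|x|/\sqrt t}\le\psi(x)\le1,\qquad\sum_x\psi(x)\le Ct^{d/2},$$

$$\psi(x)\le e^{|x-x'|/\sqrt t}\psi(x'),\qquad\mathbb E\psi(x+X_r)\le e^{r/t}\psi(x).$$

For $a\in[0,1]$, put $Z_s(a)=\mathbb E\prod_{x\in\eta_s}(1+a\psi(x))$. We claim that there is $c_1\in(0,\frac12)$ such that, for every integer $L\ge1$ with $L^d\le c_1t/2$,

$$Z_{s+L^2}(a)\le\exp\big(Ca\varepsilon t^{d/2}L^{-d}\big)\,Z_s\big((1-\varepsilon)a\big),\qquad\varepsilon=c_1L^{2-d}.\tag{5.1}$$

Note that the condition on $L$ gives $e^{L^2/t}\le1+\varepsilon$ and $L\le\sqrt t$.

To prove (5.1), condition on $\eta_s$ and tile $\mathbb Z^d$ by cubes of side $L$. In each cube, group the particles into pairs, leaving at most one unpaired.

Consider a pair $x,x'$. Let $\xi,\xi'$ be the values of $\psi$ at the endpoints of their free walks after time $L^2$. If the two walks have met, then by (R2) at most one of the particles is alive. So the pair contributes to the product a factor of at most

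$$G=(1+a\xi)(1+a\xi')-a\min(\xi,\xi')\,\mathbf 1\{\text{the walks meet by time }L^2\}.$$

Apply Lemma 2.2 and the strong Markov property at the meeting time. The remaining displacements have mean at most $C\sqrt t$, so

$$\mathbb E\big[\min(\xi,\xi');\text{ the walks meet by time }L^2\big]\ge c_2L^{2-d}\big(\psi(x)+\psi(x')\big),$$

where $c_2$ does not depend on $c_1$. Choose $c_1\le c_2/4$. Since $a\psi\le1$,

$$\begin{aligned}\mathbb EG&\le\big(1+(1+\varepsilon)a\psi(x)\big)\big(1+(1+\varepsilon)a\psi(x')\big)-4\varepsilon a\big(\psi(x)+\psi(x')\big)\\&\le\big(1+(1-\varepsilon)a\psi(x)\big)\big(1+(1-\varepsilon)a\psi(x')\big).\end{aligned}$$

An unpaired particle at $x$ contributes a factor whose mean is at most

$$1+(1+\varepsilon)a\psi(x)\le\big(1+(1-\varepsilon)a\psi(x)\big)e^{2\varepsilon a\psi(x)}.$$

The sum of $\psi$ over unpaired particles is at most $Ct^{d/2}L^{-d}$. All these bounds involve disjoint sets of free walks, so they are independent. Multiplying their expectations proves (5.1).

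Apply (5.1) $\lceil d/\varepsilon\rceil$ times. This takes a time $T_L=\lceil d/\varepsilon\rceil L^2\le C_2L^d$ and yields

$$Z_{s+T_L}(a)\le\exp\big(Cat^{d/2}L^{-d}\big)\,Z_s(e^{-d}a).\tag{5.2}$$

Let $b=\min(c_1/2,\,1/(2C_2))$. The lemma is trivial if $bt<1$. Otherwise, let $J$ be the largest integer with $2^{dJ}\le bt$.

Going backwards from time $t$, use (5.2) with $L=2^J,2^{J-1},\dots,1$. The total time used is at most $t$. Finish with the bound $Z_s(a)\le\exp(Cat^{d/2})$, which holds for every $s$. We obtain

$$\log Z_t(1)\le Ct^{d/2}\Big(e^{-dJ}+\sum_{j=0}^Je^{-d(J-j)}2^{-dj}\Big)\le Ct^{d/2}2^{-dJ}\le Ct^{d/2-1}.$$

Since $1+\psi\ge e^{\psi/2}$, the lemma follows. ∎

### 5.2 Proof of Proposition 4.2

Consider an initial configuration with a particle at $0$ and no other particle in $B(0,D)$. Let $(\xi_t)$ be the system started from the other particles, and let $X$ be an independent walk from $0$.

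Let $T$ be the first time that $X$ lands within distance $R$ of a particle of $\xi$, or that a particle of $\xi$ lands within distance $R$ of $X$. Before time $T$, the union $\xi_t\cup\{X_t\}$ evolves as the full system. So the particle at $0$ survives until time $t$ with probability at least $\mathbb P[T>t]$.

Put $s_n=(1+\varepsilon)^ns_0$ and $F_n=\mathbb P[T>s_n]$. We will choose $\varepsilon\in(0,1)$ small, then $s_0$ large, and then $D$ large.

On $\{s_{n+1}<T\le s_{n+2}\}$, the free walk of some particle of $\xi_{s_n}$ is within distance $R$ of $X$ at a time in $[s_{n+1},s_{n+2}]$. By (2.3), the conditional probability of this, given the history up to time $s_n$, is at most

$$C\varepsilon s_n\,\langle\mu_n(\cdot-X_{s_n}),\xi_{s_n}\rangle.$$

Here $\mu_n$ is a deterministic probability measure, and $\|\mu_n\|_\infty\le C(\varepsilon s_n)^{-d/2}\le s_n^{-4/3}$ if $s_0$ is large. Since $X$ is independent of $\xi$, Proposition 4.1 gives

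$$F_{n+1}-F_{n+2}\le CM\varepsilon F_n+Cs_ne^{-s_n^{1/3}}\le\tfrac18F_n+2^{-n-4},\tag{5.3}$$

for a suitable choice of $\varepsilon$ and $s_0$.

The sum over $y$ of the probability that walks from $0$ and $y$ come within distance $R$ by time $s_1$ is finite. So we can choose $D$ such that $F_1\ge1/2$, uniformly over the configurations considered.

By induction, (5.3) gives $F_{n+1}\ge F_n/2$ and $F_n\ge2^{-n-1}$ for all $n$. Hence $\mathbb P[T>t]\ge ct^{-A}$ for $t\ge1$ and some $A<\infty$.

Finally, take $s$ as in (H) for this $D$. By translation invariance, $\rho(s+t)$ is the probability that there is a particle at $0$ at time $s$ which survives until time $s+t$. Thus

$$\rho(s+t)\ge\mathbb P[\eta_s\cap B(0,D)=\{0\}]\cdot ct^{-A}.$$

This proves the proposition. ∎

## 6. The approximate rate equation

In this section we prove Proposition 4.4. Fix $k$ and write

$$t=t_k,\quad\tau=\tau_k,\quad\tau'=\tau_{k+1},\quad\sigma=t^{0.93},\quad\bar\rho=\rho(t/4),\quad\zeta=\eta_{t-\sigma}.$$

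For large $t_0$ we have $\tau\le\tau'\le2\tau\le\sigma\le t/2$. All fields are evaluated at the origin.

We use the free walks $(X^x)_{x\in\zeta}$, with time counted from $t-\sigma$. The step from $t_k$ to $t_{k+1}$ then corresponds to the window $(\sigma,\sigma+\tau]$. By (4.2), for $n\le3$ and distinct sites,

$$\mathbb P[x_1,\dots,x_n\in\zeta]\le C\bar\rho\,t^{1-n}.\tag{6.1}$$

### 6.1 Counting encounters

Write $x\sim y$, and say that two particles are *linked*, if their free walks are within distance $R$ at some time in $[0,\sigma+\tau]$. For a probability measure $\mu$ and $r\le\sigma+\tau$, define

$$S_1=\sum_x\mu(X^x_r),\qquad S_2=\sum_{x\sim y}\mu(X^x_r),\qquad S_3=\sum_{\substack{x\sim y\\ w\sim x\text{ or }w\sim y}}\mu(X^x_r).$$

The sums run over ordered tuples of distinct particles of $\zeta$.

**Lemma 6.1.** *We have*

$$\mathbb ES_2\le C\bar\rho\,\frac\sigma t,\qquad\mathbb ES_3\le C\bar\rho\,\frac{\sigma^2}{t^2},\qquad\mathbb E[S_1S_2]\le C\bar\rho\,\frac\sigma t\Big(\frac1t+\|\mu\|_\infty\Big).$$

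*Proof.* The increments of the free walks are independent of $\zeta$, and their law does not depend on the starting points. We use (6.1), fix the increments, and sum over all starting points.

If two walks make $J$ and $J'$ jumps, then at most $(2R+1)^d(1+J+J')$ relative starting positions link them. Summing $\mu(X^x_r)$ over the starting point $x$ gives $1$. Since $\mathbb EJ^2\le C\sigma^2$, the first two bounds follow.

In the product $S_1S_2$, the terms where the particle from $S_1$ belongs to the linked pair contribute at most $2\|\mu\|_\infty S_2$. The other terms involve three distinct particles and are bounded in the same way as before. ∎

### 6.2 Reduction to pairs

Write $u_{k+1}=U-G$. Here $U$ is the sum of $\check p_{\tau'}(X^x_{\sigma+\tau})$ over the particles alive at time $\sigma$, and $G$ is the same sum over those removed during the window.

Given the history up to time $t$, the variable $U$ is a sum of independent terms, each at most $C\tau^{-d/2}$. Its conditional mean is $v_k$. So $N_1=U-v_k$ satisfies

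$$\mathbb EN_1=0,\qquad\mathbb EN_1^2\le C\tau^{-d/2}\bar\rho.\tag{6.2}$$

For each pair $\{x,y\}\subset\zeta$, run the system consisting of these two particles alone, using their marked free walks. Let $\lambda_{xy}$ be the sum of $\check p_{\tau'}$ over the endpoints, at time $\sigma+\tau$, of those members of the pair that are removed during the window. Put $\Lambda=\sum_{\{x,y\}}\lambda_{xy}$.

In this subsection, $S_2$ and $S_3$ are taken with $\mu=\check p_{\tau'}$ and $r=\sigma+\tau$. We compare the number of times a particle $x$ is counted in $G$ and in $\Lambda$, according to its component in the graph of links.

* If the component has one or two elements, the two counts agree.
* Otherwise, both counts lie between $0$ and the number of particles linked to $x$. Each such link extends to a triple counted in $S_3$.

Therefore

$$\mathbb E|G-\Lambda|\le\mathbb ES_3\le C\bar\rho\,\sigma^2/t^2.\tag{6.3}$$

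Given $\zeta$, the variables $\lambda_{xy}$ for disjoint pairs are independent. Also $0\le\lambda_{xy}\le C\tau^{-d/2}\mathbf 1\{x\sim y\}$. Thus $N_2=\Lambda-\mathbb E[\Lambda\mid\zeta]$ satisfies

$$\mathbb EN_2=0,\qquad\mathbb EN_2^2\le C\tau^{-d/2}\,\mathbb E[S_2+S_3]\le C\tau^{-d/2}\bar\rho.\tag{6.4}$$

### 6.3 The mean loss

We have $\mathbb E[\Lambda\mid\zeta]=\frac12\sum_{x\ne y}K(x,y)\zeta(x)\zeta(y)$. Decomposing according to the time and place of the removal gives

$$K(x,y)=\int_\sigma^{\sigma+\tau}\sum_z\check p_{\tau'+\sigma+\tau-r}(z)\sum_{a,b}m(a,b;z)\,Q_r(x,y;a,b)\,dr.$$

Under the measure $\check p_{\tau'+\sigma+\tau-r}$, the mean of $|z|$ is at most $C\sqrt\tau$. So (3.1), (3.2) and (3.3) imply

$$\sum_{x,y}\big|K(x,y)-2\kappa\tau\,\check p_\sigma(x)\check p_\sigma(y)\big|\le C\tau(\tau/\sigma)^{1/2}.$$

Put $V=\langle\check p_\sigma,\zeta\rangle$. Using (6.1) for the off-diagonal terms of $V^2$, and (2.1) for the diagonal terms, we get

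$$\mathbb E\big|\mathbb E[\Lambda\mid\zeta]-\kappa\tau V^2\big|\le C\tau\bar\rho\Big(\frac{(\tau/\sigma)^{1/2}}t+\sigma^{-d/2}\Big).\tag{6.5}$$

It remains to replace $V$ by $v_k$. Now take $\mu=\check p_{\tau+\tau'}$ and $r=\sigma$ in Lemma 6.1. The variable $v_k$ is the part of $S_1$ that comes from living particles, and every removed particle has a link. Hence $0\le S_1-v_k\le S_2$, and

$$\mathbb E|S_1^2-v_k^2|\le2\,\mathbb E[S_1S_2]\le C\bar\rho\,\sigma/t^2.\tag{6.6}$$

For any summable function $g$, (6.1) gives

$$\mathbb E\langle g,\zeta\rangle^2\le C\bar\rho\big(\|g\|_1^2/t+\|g\|_1\|g\|_\infty\big).$$

Taking $g=\check p_\sigma$ yields $\mathbb EV^2\le C\bar\rho/t$.

Next, $\mathbb E[S_1\mid\zeta]-V=\langle\check p_{\sigma+\tau+\tau'}-\check p_\sigma,\zeta\rangle$, and $\mathbb E\operatorname{Var}(S_1\mid\zeta)\le C\tau^{-d/2}\bar\rho$. By (2.2),

$$\mathbb E(S_1-V)^2\le C\bar\rho\Big(\frac\tau{\sigma t}+\tau^{-d/2}\Big)\le C\,\frac{\bar\rho}t\,\frac\tau\sigma.$$

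Cauchy–Schwarz and (6.6) now give

$$\mathbb E|V^2-v_k^2|\le C\,\frac{\bar\rho}t\Big((\tau/\sigma)^{1/2}+\frac\sigma t\Big).\tag{6.7}$$

### 6.4 Proof of Proposition 4.4

We have $|f_k(z)-z+\kappa\tau z^2|\le\kappa^2\tau^2z^3$, and $\mathbb Ev_k^3\le C\bar\rho\,t^{-2}$ by (4.1). Combining this with (6.3), (6.5) and (6.7), we can write

$$\Delta_k=N_1-N_2+e,$$

where

$$\mathbb E|e|\le C\delta_k\bar\rho\,\Big(\frac{\sigma^2}{\tau t}+\Big(\frac\tau\sigma\Big)^{1/2}+t\sigma^{-d/2}+\frac\sigma t+\frac\tau t\Big).$$

Since $d\ge3$, the five terms in the bracket are at most $t^{-0.04}$, $t^{-0.015}$, $t^{-0.395}$, $t^{-0.07}$ and $t^{-0.1}$, respectively. Hence $\mathbb E|e|\le C\delta_kt^{-\beta}\bar\rho$. As $N_1$ and $N_2$ have mean zero, this also bounds $|\mathbb E\Delta_k|$.

Finally, let $\theta=\frac12\delta_kt^{-1-\beta}=\frac12t^{-1.11}$. By (6.2) and (6.4),

$$\mathbb E\big(|N_1-N_2|-\theta\big)_+\le\frac{\mathbb E(N_1-N_2)^2}\theta\le C\bar\rho\,t^{-1.35+1.11}\le C\delta_kt^{-\beta}\bar\rho.$$

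This proves (4.3). The last assertion of the proposition follows from $\bar\rho\le C/t$. ∎

## 7. Concluding remarks

**Remark 7.1.** Consider simple random walk with one of the rules (a)–(c), and suppose that $\rho(0)>0$.

To check (H), start from a particle at $0$ and go through the other sites of $B(0,D)$ in order of increasing $\ell^1$ norm. At each site, ring a clock that points to a neighbour of larger $\ell^1$ norm. No such jump lands at or next to $0$. With positive probability no other ring affects $B(0,D)$ during a unit of time, and the particle at $0$ is then left alone in the box.

To compute $\kappa$, let $\mathcal N=\{z:\|z\|_1\le1\}$. Under (a) or (b), the sum in (1.1) is, up to a bounded error, the expected volume swept by $\mathcal N$ along a rate-two simple random walk. This volume is asymptotic to $2r\operatorname{cap}(\mathcal N)$.

A walk started outside $\mathcal N$ enters it at a neighbour of $0$, and from there it hits $0$ with probability $1-\gamma$. Hence $\gamma=\operatorname{cap}(\{0\})=(1-\gamma)\operatorname{cap}(\mathcal N)$, which gives $\kappa=\gamma/(1-\gamma)$. Under (c), each reaction removes two particles, so $\kappa$ is doubled.

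**Remark 7.2.** Without (H), the proof of Corollary 4.3 still gives $\mathbb P[0,x\in\eta_t]\le Ct^{-2}$ for $x\ne0$. If (H) fails for some $D$, summing over $x\in B(0,D)\setminus\{0\}$ yields $\rho(t)=O(t^{-2})$. So (H) is necessary for Theorem 1.1.

The condition can indeed fail. Take simple random walk and $R=2$, and remove all particles in $B(y,R)$ whenever the jumping particle is not alone there. Start from a randomly shifted periodic array of widely separated adjacent pairs. Each pair disappears at its first jump, so $\rho(t)=\rho(0)e^{-2t}$.

**Remark 7.3.** Our argument does not cover $d=2$, where one expects the density to be asymptotic to $C(\log t)/t$. A diffusive box then contains only about $\log t$ particles. The relative errors in Section 6 would be negative powers of $\log t$ at best, and these are too large to be summed as in (4.5).

The argument also uses the fact that reactions only remove particles. Rules that displace or create particles destroy the domination by free walks, and we do not treat them.

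## References

1. R. Arratia. Limiting point processes for rescalings of coalescing and annihilating random walks on $\mathbb Z^d$. *Ann. Probab.* 9 (1981), 909–936.
2. J. van den Berg and H. Kesten. Asymptotic density in a coalescing random walk model. *Ann. Probab.* 28 (2000), 303–352.
3. J. van den Berg and H. Kesten. Randomly coalescing random walk in dimension $\ge3$. In *In and Out of Equilibrium*, Progr. Probab. 51, Birkhäuser, 2002, 1–45.
4. M. Bramson and D. Griffeath. Asymptotics for interacting particle systems on $\mathbb Z^d$. *Z. Wahrsch. Verw. Gebiete* 53 (1980), 183–196.
5. A. Hammond and F. Rezakhanlou. The kinetic limit of a system of coagulating Brownian particles. *Arch. Ration. Mech. Anal.* 185 (2007), 1–67.
6. J. Hermon, S. Li, D. Yao and L. Zhang. Mean field behavior during the Big Bang regime for coalescing random walks. *Ann. Probab.* 50 (2022), 1813–1884.
7. H. Kesten. Coalescing and annihilating random walk with "action at a distance". *J. Anal. Math.* 80 (2000), 183–256.
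8. R. Lang and X. X. Nguyen. Smoluchowski's theory of coagulation in colloids holds rigorously in the Boltzmann–Grad limit. *Z. Wahrsch. Verw. Gebiete* 54 (1980), 227–280.
9. B. Ráth and D. Valesin. Percolation on the stationary distributions of the voter model. *Ann. Probab.* 45 (2017), 1899–1951.
10. M. von Smoluchowski. Versuch einer mathematischen Theorie der Koagulationskinetik kolloider Lösungen. *Z. Phys. Chem.* 92 (1917), 129–168.
11. F. Spitzer. *Principles of Random Walk*, 2nd edition. Springer, 1976.
12. A.-S. Sznitman. Propagation of chaos for a system of annihilating Brownian spheres. *Comm. Pure Appl. Math.* 40 (1987), 663–690.
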